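\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{Rema}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\meas}{meas}

\title[Vortex stretching for helicoidal flows]
{Unbounded vortex stretching for helicoidal Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large time behavior of the global helicoidal solutions without swirl of the three-dimensional incompressible Euler equations. When the vertical vorticity is compactly supported and odd with respect to two lines, we prove that \emph{every} nonzero solution sends all its energy to spatial infinity, and that all the $L^p$ norms of its vorticity tend to infinity. No condition is imposed on the sign, the size or the shape of the data. Under a sign condition, the support of the vorticity expands at least linearly in time. Without these symmetry and sign conditions, the vorticity grows at most like $t^{4/3}$.
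\end{abstract}

\medskip

\noindent{\bf AMS Subject Classifications}: 35Q31 (35B40, 76B03, 76B47)\\
{\bf Keywords}: Helicoidal Euler flows; Vortex stretching; Growth of vorticity; Local energy decay.

\section{Introduction}

We consider an ideal incompressible fluid in $\cD=\RR^2\times\TT$, where $\TT=\RR/2\pi\ZZ$. Its velocity $u$ and its pressure $\Pi$ obey
$$
{\rm(E)}\qquad
\left\{\begin{array}{l}
\partial_t u+(u\cdot\nabla)u+\nabla\Pi=0,\qquad (t,x)\in\RR_+\times\cD,\\
\dv u=0,\\
u_{|t=0}=u^0,
\end{array}\right.
$$
and the vorticity $\omega=\curl u$ solves
$$
\partial_t\omega+(u\cdot\nabla)\omega=(\omega\cdot\nabla)u.
$$
By the criterion of Beale, Kato and Majda \cite{BKM}, a smooth solution can break down only if the stretching term on the right makes $\omega$ unbounded. Such solutions are constructed in recent preprints, see \cite{ABC,Zheng} and the references therein. There are, however, two classical families of flows in which stretching is present and smooth solutions are global: the axisymmetric flows and the helicoidal flows, both without swirl. For these families the basic question is what stretching does over long times. It is expected that growth is the rule for Euler flows rather than the exception \cite{Yud,DE}, but the known examples rely on special data.

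For axisymmetric flows without swirl in $\RR^3$, global existence is due to Ukhovskii and Yudovich \cite{UY}; see \cite{Dan,AHK} for bounded vorticity and for critical spaces. Childress \cite{Chi} predicted that the fastest growth of $\|\omega(t)\|_{L^\infty}$ is $t^{4/3}$, and Lim and Jeong \cite{LJ} proved this upper bound. Lower bounds were obtained by Choi and Jeong \cite{CJ}, by Gustafson, Miller and Tsai \cite{GMT}, and by Egamberganov and Yao \cite{EY}, who also treated smooth compactly supported vorticities. Cao, Fan and Qin \cite{CFQ} reached linear growth by means of monotone mixed moments, and a solution with the rate $t^{4/3}$ is constructed in the very recent preprint \cite{Coll}. These lower bounds concern anti-parallel flows, whose angular vorticity is odd in $z$ and has \emph{one sign} in the upper half-space.

We now turn to the second family. We use cylindrical coordinates $(r,\theta,z)$, we normalize the pitch to one by scaling, and we set
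$$
h=re_\theta+e_z,\qquad b=|h|=\sqrt{1+r^2}.
$$

\begin{definition}
A vector field $u=u_re_r+u_\theta e_\theta+u_ze_z$ is helicoidal without swirl if $u_r$, $u_\theta$, $u_z$ depend only on $r$ and $\theta-z$, and if $u\cdot h=0$.
\end{definition}

For such a solution of (E) one has
\begin{equation}\label{struct}
\omega=\omega_z\,h,\qquad \partial_t\omega_z+u\cdot\nabla\omega_z=0.
\end{equation}
Thus $|\omega|=b|\omega_z|$ grows when vorticity moves away from the axis. Global existence was proved by Dutrifoy \cite{Dut}, Danchin \cite{Dan}, Ettinger and Titi \cite{ET}, and Guo and Zhao \cite{GZ}; weaker solutions and exterior domains are treated in \cite{BLL,JLN,DLN}. Our starting point is the paper of Abidi and Sakrani \cite{AS} on critical Besov spaces, where $\|\omega(t)\|_{L^\infty}$ is bounded by an exponential of $t$ and the critical norms by a triple exponential. To our knowledge, it was not known whether the vorticity of a single such flow is unbounded. We show that this happens for all nonzero data in a natural symmetry class.

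We denote by $w$ the restriction of $\omega_z$ to the plane $z=0$. It determines $\omega$.

\begin{definition}\label{def}
A datum $u^0$ is admissible if it belongs to $L^2(\cD)$, is divergence free and helicoidal without swirl, and if $w^0$ is bounded and compactly supported. It is alternating if, in addition, $w^0$ is odd with respect to two distinct lines through the origin.
\end{definition}

The simplest example is a function $w^0$ which is odd in $x_1$ and odd in $x_2$. In general, if $w^0\neq0$, the two reflections generate a finite dihedral group, since otherwise $w^0$ would be both radial and odd. After a rotation, $w^0$ is then odd with respect to both sides of a sector
\begin{equation}\label{sector}
\Sigma=\{(r,\theta):\ r>0,\ |\theta|<\beta\},\qquad \beta=\frac{\pi}{2m},\quad m\ge2 \ \text{ an integer}.
\end{equation}
Admissible data give rise to unique global solutions, which are smooth if the data are (see Proposition \ref{WP}). We write $R(t)$ for the largest value of $r$ on the support of $w(t)$, and $c_0,C_0$ for positive constants depending on $u^0$. Here is the main result.

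\begin{theorem}\label{main}
Let $u^0\ne0$ be alternating, and let $u$ be the solution of {\rm(E)}.

\noindent{\rm i)} Although $\|u(t)\|_{L^2}$ is constant, $u(t)\to0$ locally uniformly as $t\to+\infty$. Moreover, for every $\rho\ge2$,
\begin{equation}\label{LED}
\int_0^\infty\!\!\int_{\{r\le\rho\}}\min(1,r)\,|u|^2\,dx\,dt\le C_0\,\rho^2.
\end{equation}
{\rm ii)} For every $p\in[1,\infty]$,
$$
\lim_{t\to+\infty}\|\omega(t)\|_{L^p}=+\infty .
$$
More precisely, for every $K\ge2$,
\begin{equation}\label{meas}
\begin{aligned}
\meas\{t\ge0:\ \|\omega(t)\|_{L^p}\le K\}&\le C_0K^3\log K,\\
\meas\{t\ge0:\ R(t)\le K\}&\le C_0K^2.
\end{aligned}
\end{equation}
\end{theorem}

In particular, for large $T$ one has $\|\omega(t)\|_{L^p}\ge c_0(T/\log T)^{1/3}$ for at least half of the times $t\in[0,T]$. A sign condition gives better rates, which hold at all large times.

\begin{theorem}\label{signed}
Let $u^0\neq0$ be alternating, and assume that $w^0$ has one sign in $\Sigma$. Then \eqref{LED} holds with $C_0\rho$ in place of $C_0\rho^2$, and for all sufficiently large $t$,
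\begin{equation}\label{far}
\int_{\{r\ge c_0t\}}|\omega(t)|\,dx\ge c_0\Big(\frac{t}{\log t}\Big)^{1/2}.
\end{equation}
Consequently, for all sufficiently large $t$:

\noindent{\rm i)} $R(t)\ge c_0t$, and $\|\omega(t)\|_{L^p}\ge c_0(t/\log t)^{1/2}$ for every $p\in[1,\infty]$;

\noindent{\rm ii)} $\|\omega(t)\|_{L^\infty}\ge c_0t$ if $|w^0|$ is the indicator function of a set;

\noindent{\rm iii)} $\|\omega(t)\|_{L^\infty}\ge c_0\,t\,(t\log t)^{-\frac{\alpha}{2+2\alpha}}$ if $\meas\{0<|w^0|\le\lambda\}\le C_0\lambda^{1/\alpha}$ for some $\alpha>0$ and all $\lambda>0$.
\end{theorem}

Case iii) applies to the profile $(1-|x-x_*|^2/\varepsilon^2)_+^\alpha$ placed inside $\Sigma$. Hence every exponent smaller than one is exceeded by some H\"older continuous vorticity. In the opposite direction, the exponential bound of \cite{AS} can be replaced by a power of $t$.

\begin{theorem}\label{upper}
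For every admissible datum and every $t\ge0$,
$$
R(t)+\|\omega(t)\|_{L^\infty}\le C_0(1+t)^{4/3},\qquad \|u(t)\|_{L^\infty}\le C_0(1+t)^{1/3}.
$$
\end{theorem}

\begin{Rema}
Every bounded function with bounded support in $\Sigma$ is the restriction of $w^0$ for some alternating datum. Indeed, one solves \eqref{ell} below in $\Sigma$ with the Dirichlet condition, by the Lax--Milgram lemma and \eqref{poinc}, and one extends the solution by odd reflections. The datum is smooth if the function belongs to $C_c^\infty(\Sigma)$. Thus Theorem \ref{main} applies to all nonzero elements of an infinite-dimensional vector space. In this space, zero is the only solution which is steady or time-periodic, or whose orbit is precompact in $L^2$. Some hypothesis is necessary, since a radial $w^0$ with zero mean gives a steady admissible flow.
\end{Rema}

\begin{Rema}
Theorems \ref{signed} and \ref{upper} are the helicoidal counterparts of the results of \cite{CFQ} and \cite{LJ}. We know of no axisymmetric counterpart of Theorem \ref{main}. Our lower bounds do not match the upper bound: we do not prove that the exponent $4/3$ is attained by a helicoidal flow. We also leave open the case where $w^0$ is odd with respect to a single line.
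\end{Rema}

\noindent{\bf Scheme of the proof and organization of the paper.}
We look for a weight $\varphi$ such that $\int_\Sigma\varphi w$ decreases at a rate which controls the local energy, as in a Morawetz estimate. The use of monotone moments comes from the work of Iftimie, Sideris and Gamblin \cite{ISG} in the plane and from \cite{CJ} in the axisymmetric case. Their derivatives were written as quadratic forms in the velocity in \cite{EY,CFQ}; see also \cite{CI} for an earlier estimate of this kind. The far-field weights that we use are modelled on the mixed moments of \cite{CFQ}.

In the axisymmetric case the basic weight is $z$. It is unbounded, and the sign of the vorticity is needed to bound the moment from below. Here the role of $z$ is played by the angle $\theta$, which is bounded in $\Sigma$. The moment is then controlled by the conserved $L^1$ norm of $w$, whatever its sign. The difficulty is that the helicoidal geometry is almost planar near the axis and almost axisymmetric far from it. Neither the planar weight $r\sin\theta$ nor the weight $\theta$ gives a quadratic form with a sign. The main step is the construction of an explicit bounded weight, interpolating between these two, whose form is negative definite in the whole sector (Proposition \ref{key}). The energy must then leave every bounded set, and it can do so only by carrying vorticity along.

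Section 2 contains two elliptic lemmas and the well-posedness result that we use. In Section 3 we reduce the problem to the sector and construct the weights. The theorems are proved in Section 4, and an elementary inequality is checked in the Appendix.

\medbreak\noindent{\bf Notations:} The letter $C$ denotes constants which do not depend on the solution. The constants $c_0,C_0$ may change from line to line, but never depend on $t$, $\rho$, $K$ or $p$. Norms without indication of domain are taken on $\cD$. On $\RR^2$ and on $\Sigma$, $dx=r\,dr\,d\theta$. We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $]-\infty,1]$ and $\chi=1$ on $[2,+\infty[$.

\section{The functional tools}

\begin{lemma}\label{divcurl}
Let $B\subset\RR^3$ be a ball of radius $\ell$, and let $B'$ be the concentric ball of radius $\ell/2$. If $U\in L^2(B)$ is divergence free and has bounded curl, then
$$
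\|U\|_{L^\infty(B')}+\ell^{1/2}[U]_{C^{1/2}(B')}\le C\big(\ell\,\|\curl U\|_{L^\infty(B)}+\ell^{-3/2}\|U\|_{L^2(B)}\big).
$$
\end{lemma}

\begin{proof}
By scaling we may take $\ell=1$. The Calder\'on--Zygmund inequality bounds the field $U_1=\curl(-\Delta)^{-1}({\bf 1}_B\curl U)$ in $W^{1,6}(B)\subset C^{1/2}(B)$ by $C\|\curl U\|_{L^\infty(B)}$. The difference $U-U_1$ is harmonic in $B$, so its $C^1(B')$ norm is controlled by its $L^2(B)$ norm.
\end{proof}

The next lemma is a form of the Brezis--Gallouet inequality \cite{BG}.

\begin{lemma}\label{BGl}
Let $B\subset\RR^2$ be a disc of radius one, and let $f$ be a Lipschitz function which vanishes at some point of $B$. For every $\delta\in]0,1]$,
$$
\|f\|_{L^\infty(B)}\le C\big(\delta\,\|\nabla f\|_{L^\infty(B)}+\sqrt{\log(2/\delta)}\,\|\nabla f\|_{L^2(B)}\big).
$$
\end{lemma}

\begin{proof}
If $f_B$ is the mean value of $f$, then $|f(x)-f_B|\le C\int_B|x-y|^{-1}|\nabla f(y)|\,dy$ for $x\in B$, see \cite[Lemma 7.16]{GT}. We use the $L^\infty$ norm where $|x-y|\le\delta$ and the Cauchy--Schwarz inequality elsewhere. Taking for $x$ a zero of $f$ gives the same bound for $|f_B|$.
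\end{proof}

We finally recall the following known result, see \cite{GZ} and \cite{Dan}.

\begin{proposition}\label{WP}
For every admissible datum, {\rm(E)} has a unique global solution $u\in L^\infty(\RR_+;L^2)$ whose vorticity is bounded and has bounded support on each bounded time interval. This solution is helicoidal without swirl and $\|u(t)\|_{L^2}=\|u^0\|_{L^2}$. Moreover $u(t)$ is log-Lipschitz, $\nabla u(t)\in L^p$ for $2\le p<\infty$, and $\omega_z$ is transported by the volume-preserving flow of $u$.
\end{proposition}

Smoothness of the datum is propagated, by \cite{BKM}.

\section{Geometric properties of the flow}

The vectors $e_r$ and $e_s=(e_\theta-re_z)/b$ form an orthonormal basis of the plane orthogonal to $h$. We can therefore write
$$
u=u_re_r+u_se_s,\qquad |u|^2=u_r^2+u_s^2 .
$$
From now on $u_r$, $u_s$ and $w$ are regarded as functions on the plane $z=0$. The following reduction is classical \cite{ET,AS}.

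\begin{proposition}\label{red}
Let $u$ be the solution associated with an admissible datum. The planar field $v=u_re_r+b\,u_se_\theta$ is divergence free, and $w$ is transported by its flow. There is a function $\psi\in W^{2,p}_{\rm loc}(\RR^2)$, for all $p<\infty$, such that $\psi(0)=0$ and
\begin{equation}\label{stream}
ru_r=\partial_\theta\psi,\qquad b\,u_s=-\partial_r\psi,
\end{equation}
\begin{equation}\label{ell}
rw=-\partial_r\Big(\frac r{b^2}\,\partial_r\psi\Big)-\frac1r\,\partial_\theta^2\psi .
\end{equation}
If $w^0$ is odd with respect to the sides of $\Sigma$, then so are $w(t)$ and $\psi(t)$. In that case the flow of $v$ preserves $\Sigma$, and for every $r>0$,
\begin{equation}\label{poinc}
\int_{-\beta}^\beta\psi^2\,d\theta\le r^2\int_{-\beta}^\beta u_r^2\,d\theta .
\end{equation}
\end{proposition}

\begin{proof}
We have $u_\theta=u_s/b$ and $u_z=-ru_s/b$, hence $u_\theta-ru_z=b\,u_s$. On functions of $(r,\theta-z)$ one has $\partial_z=-\partial_\theta$. It follows that $u\cdot\nabla=v\cdot\nabla$ on such functions, and that $\dv v=\dv u=0$. In Cartesian coordinates $v=(u_1+x_2u_3,\,u_2-x_1u_3)$, so $v$ has the local regularity of $u$. We take for $\psi$ the stream function of $v$. Then \eqref{ell} is the formula $r\omega_z=\partial_r(ru_\theta)-\partial_\theta u_r$.

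The half-turns $(r,\theta,z)\mapsto(r,\pm2\beta-\theta,-z)$ are symmetries of (E), and they change $h$ into $-h$. If $w^0$ is odd, they leave $\omega^0$ invariant. They also leave $u^0$ invariant, since a divergence free field in $L^2(\cD)$ is determined by its curl. By uniqueness $u(t)$ is invariant, which means that $u_r$ is even and $u_s$ is odd with respect to the sides of $\Sigma$. Hence $\psi$ and $w$ are odd. In particular $\psi=0$ on $\partial\Sigma$, so $v$ is tangent to $\partial\Sigma$, and \eqref{poinc} is Poincar\'e's inequality.
\end{proof}

In the rest of this section the datum is alternating. To a function $\varphi$ on $\Sigma$ we associate
$$
\mu=\frac{\partial_\theta\varphi}r,\qquad \nu=\frac{\partial_r\varphi}r,
$$
and the quadratic form
\begin{equation}\label{Q}
\cQ_\varphi(u)=\partial_r\mu\;u_r^2-\Big(\partial_r\mu+\frac r{b^2}\,\mu\Big)u_s^2+\Big(\frac br\,\partial_\theta\mu-\frac rb\,\partial_r\nu\Big)u_ru_s .
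\end{equation}

\begin{definition}
A multiplier is a function $\varphi\in C^1(\overline\Sigma)\cap C^2(\overline\Sigma\setminus\{0\})$ such that $\nabla\varphi$ and the coefficients of $\cQ_\varphi$ are bounded, and
$$
\partial_r\varphi(r,\beta)\ge0\ge\partial_r\varphi(r,-\beta)\qquad\text{for all }r>0 .
$$
\end{definition}

\begin{proposition}\label{mult}
For every multiplier $\varphi$,
$$
\frac d{dt}\int_\Sigma\varphi\,w\,dx\le\int_\Sigma\cQ_\varphi(u)\,dx .
$$
\end{proposition}

\begin{proof}
Since $w$ is transported by an area-preserving flow of $\Sigma$, the left-hand side equals $\int_\Sigma w\,v\cdot\nabla\varphi\,dx$. In this proof, subscripts on $\psi$, $\mu$ and $\nu$ denote derivatives, and $a=r/b^2$. We have
$$
v\cdot\nabla\varphi=\nu\psi_\theta-\mu\psi_r,\qquad rw=-\partial_r(a\psi_r)-\psi_{\theta\theta}/r .
$$
The product of these two expressions is the sum of the four terms
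\begin{align*}
\mu\psi_r\,\partial_r(a\psi_r)&=\partial_r\big(\tfrac12\mu a\psi_r^2\big)-\tfrac12(a\mu_r-a'\mu)\psi_r^2,\\
-\nu\psi_\theta\,\partial_r(a\psi_r)&=-\partial_r(\nu a\psi_r\psi_\theta)+\partial_\theta\big(\tfrac12\nu a\psi_r^2\big)+a\nu_r\psi_r\psi_\theta-\tfrac12a\nu_\theta\psi_r^2,\\
\frac\mu r\,\psi_r\psi_{\theta\theta}&=\partial_\theta\Big(\frac\mu r\psi_r\psi_\theta\Big)-\partial_r\Big(\frac\mu{2r}\psi_\theta^2\Big)-\frac{\mu_\theta}r\psi_r\psi_\theta+\Big(\frac{\mu_r}{2r}-\frac\mu{2r^2}\Big)\psi_\theta^2,\\
-\frac\nu r\,\psi_\theta\psi_{\theta\theta}&=-\partial_\theta\Big(\frac\nu{2r}\psi_\theta^2\Big)+\frac{\nu_\theta}{2r}\psi_\theta^2 .
\end{align*}
These identities hold for $r>0$ because $\psi\in W^{2,p}_{\rm loc}$. Using $\nu_\theta=\mu_r+\mu/r$, $a'/a=1/r-2r/b^2$ and \eqref{stream}, we obtain
$$
r\,w\,v\cdot\nabla\varphi=r\,\cQ_\varphi(u)+\partial_rF+\partial_\theta G,
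$$
where
$$
F=r\Big(\frac\mu2(u_s^2-u_r^2)+\frac{\partial_r\varphi}b\,u_ru_s\Big),\qquad
G=\frac{\partial_r\varphi}2(u_s^2-u_r^2)-\mu\,b\,u_ru_s .
$$
We integrate over $\{\varepsilon<r<N,\ |\theta|<\beta\}$ with respect to $dr\,d\theta$. On the sides $u_s=0$, so the contribution of $G$ is
$$
-\frac12\int_\varepsilon^N\Big[\partial_r\varphi\;u_r^2\Big]_{\theta=-\beta}^{\theta=\beta}dr\le0 .
$$
Since $|F|$ is bounded by a constant times $r|u|^2$, its contribution at $r=\varepsilon$ tends to zero with $\varepsilon$. As $u\in L^2$, its contribution at $r=N$ tends to zero along a sequence $N\to\infty$.
\end{proof}

We come to the main construction.

\begin{proposition}\label{key}
Let $\tau=1/b$ and $\kappa=\tau^2(3-2\tau)$. The function
$$
\varphi_0=\frac r{1+b}\,\big(\theta-\kappa\,(\theta-\sin\theta)\big)
$$
is a multiplier. It satisfies $|\varphi_0|\le\beta$ and
\begin{equation}\label{coerc}
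\cQ_{\varphi_0}(u)\le-\frac1{320}\,\frac r{b^4}\,|u|^2\qquad\text{in }\Sigma .
\end{equation}
\end{proposition}

\begin{proof}
We set
$$
\Theta=r\partial_r,\qquad P=\frac1{1+b}=\frac\tau{1+\tau},\qquad d=\theta-\sin\theta,\qquad\gamma=1-\cos\theta,
$$
so that $\varphi_0=r\Phi$ with $\Phi=P(\theta-\kappa d)$. Since $0\le\kappa\le1$, we have $|\varphi_0|\le|\theta|$. Moreover $1-\kappa=O(r^4)$ at the origin, so $\varphi_0=Px_2+rP(1-\kappa)d$ belongs to $C^1(\overline\Sigma)$. From $\Theta\tau=-\tau(1-\tau^2)$ we get
\begin{align*}
\Theta P&=-(1-\tau)P,&\Theta^2P&=(1-3\tau+\tau^2+\tau^3)P,\\
\Theta\kappa&=-6\tau^2(1-\tau)(1-\tau^2),&\Theta^2\kappa&=6\tau^2(1-\tau)(1-\tau^2)(2-\tau-5\tau^2).
\end{align*}
In particular
$$
\partial_r\varphi_0=\Phi+\Theta\Phi=P\big(\tau(\theta-\kappa d)-d\,\Theta\kappa\big)
$$
is bounded and has the sign of $\theta$.

\smallskip\noindent{\it Step 1: The diagonal terms.}
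We have $\mu=PW$ with $W=1-\kappa\gamma$. Put
$$
D=(1-\tau)\Big(\frac W{1+\tau}-12\gamma\tau^2\Big).
$$
Since $\Theta\mu=W\,\Theta P-P\gamma\,\Theta\kappa$ and $r^2/b^2=1-\tau^2$, we find
$$
r\,\partial_r\mu=-(1-\tau^2)P\,\frac{W+D}2,\qquad r\Big(\partial_r\mu+\frac r{b^2}\mu\Big)=(1-\tau^2)P\,\frac{W-D}2 .
$$

\noindent{\it Step 2: The cross term.}
Let $q$ be the coefficient of $u_ru_s$ in \eqref{Q}. As $r^2\partial_r\nu=(\Theta^2-1)\Phi$, we have
$$
rq=b\,\big(\partial_\theta^2\Phi+\tau^2(1-\Theta^2)\Phi\big).
$$
Now $\partial_\theta^2\Phi=-P\kappa(\theta-d)$, and $\tau^2(1-\Theta^2)P=\kappa_*P$ with $\kappa_*=\tau^3(3-\tau-\tau^2)$. Therefore
$$
\frac{rq}{bP}=-(\kappa-\kappa_*)\,\theta+d\,\Big(\kappa(1-\kappa_*)+\tau^2\big(\Theta^2\kappa-2(1-\tau)\Theta\kappa\big)\Big).
$$
We insert the factorizations
\begin{align*}
\kappa-\kappa_*&=\tau^2(1-\tau)^2(3+\tau),\\
1-\kappa_*&=(1-\tau)^2(1+2\tau+3\tau^2+\tau^3),\\
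\Theta^2\kappa-2(1-\tau)\Theta\kappa&=6\tau^2(1-\tau)(1-\tau^2)(4-3\tau-5\tau^2).
\end{align*}
This gives $rq=(1-\tau^2)P\,Y$, where
\begin{equation}\label{YZ}
\begin{aligned}
Y&=-\tau(1-\tau)\Big(\frac{3+\tau}{1+\tau}\,\theta-d\,Z\Big),\\
Z&=\frac{(3-2\tau)(1+2\tau+3\tau^2+\tau^3)}{1+\tau}+6\tau^2(4-3\tau-5\tau^2).
\end{aligned}
\end{equation}

\noindent{\it Step 3: Conclusion.}
Since $(1-\tau^2)P/r=r\tau^3/(1+\tau)$, the two previous steps yield
$$
\cQ_{\varphi_0}(u)=-\frac{r\tau^3}{2(1+\tau)}\Big((W+D)u_r^2+(W-D)u_s^2-2Yu_ru_s\Big).
$$
The coefficients are bounded, so $\varphi_0$ is a multiplier. By Lemma \ref{alg} of the Appendix, $W^2-D^2-Y^2\ge\tau/40$. As $0<W\le1$, the smallest eigenvalue of the form in parentheses is
$$
W-\sqrt{D^2+Y^2}=\frac{W^2-D^2-Y^2}{W+\sqrt{D^2+Y^2}}\ge\frac\tau{80},
$$
and \eqref{coerc} follows.
\end{proof}

The weight in \eqref{coerc} decays like $r^{-3}$. To improve it at large distances we use a second family of multipliers.

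\begin{lemma}\label{farmult}
Let $f\in C^2(\RR_+)$ vanish on $[0,1]$ and satisfy $0\le f'\le A$ and $r|f''|\le A$. Then $\varphi=(\theta+\beta)f(r)$ and $\varphi=(\theta-\beta)f(r)$ are multipliers, and
\begin{equation}\label{f1}
|\cQ_\varphi(u)|\le CA\,\frac{|u|^2}r\,{\bf 1}_{\{r\ge1\}} .
\end{equation}
At every point where $r|f''|\le2f'$, one has
\begin{equation}\label{f2}
\cQ_\varphi(u)\le\Big(\frac fr\Big)'u_r^2-\frac{f'}{2r}\,u_s^2+CA\,\frac{|u|^2}{r^3}.
\end{equation}
\end{lemma}

\begin{proof}
The conditions on the sides of $\Sigma$ follow from $f'\ge0$. Here $\mu=f/r\le A$, and \eqref{Q} becomes
$$
\cQ_\varphi(u)=\Big(\frac fr\Big)'u_r^2-\frac{f'}r\,u_s^2+\frac f{r^2b^2}\,u_s^2-(\theta\pm\beta)\,\frac rb\,\Big(\frac{f'}r\Big)'u_ru_s .
$$
This gives \eqref{f1}. If $r|f''|\le2f'$, the last term is at most
$$
\frac{5f'}{r^2}\,|u_ru_s|\le\frac{f'}{2r}\,u_s^2+\frac{13f'}{r^3}\,u_r^2,
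$$
whence \eqref{f2}.
\end{proof}

\section{Proof of the theorems}

\subsection{A priori estimates and the upper bound}

We begin with a bound on the velocity which is uniform in time. As in \cite{Chi,LJ}, it combines the conservation of energy with the transport of $\omega_z$.

\begin{proposition}\label{vel}
For every admissible datum, every $(t,x)\in\RR_+\times\cD$ and every $\ell\in]0,1]$,
\begin{equation}\label{v1}
|u(t,x)|\le C\Big(\ell\,\|\omega(t)\|_{L^\infty(B(x,\ell))}+\frac{\|u^0\|_{L^2}}{\ell\,\sqrt{b(x)}}\Big).
\end{equation}
In particular,
\begin{equation}\label{v2}
|u(t,x)|\le C_0\,b(x)^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
Let $S_\sigma$ be the screw motion $(r,\theta,z)\mapsto(r,\theta+\sigma,z+\sigma)$. It is an isometry of $\cD$ which leaves $|u|$ invariant. For $|\sigma|\le\pi$, the distance between $x$ and $S_\sigma x$ is
$$
\big(4r^2\sin^2(\sigma/2)+\sigma^2\big)^{1/2}\ge\frac2\pi\,b\,|\sigma| .
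$$
Let $N\ge b/\ell$ be the integer part of $2b/\ell$. The $N$ balls of radius $\ell$ centered at the points $S_{2\pi j/N}\,x$ are disjoint, and they carry the same energy. Hence $\|u(t)\|^2_{L^2(B(x,\ell))}\le(\ell/b)\|u^0\|_{L^2}^2$, and Lemma \ref{divcurl} gives \eqref{v1}. By \eqref{struct}, $|\omega|\le2b(x)\|w^0\|_{L^\infty(\RR^2)}$ on $B(x,\ell)$. The choice $\ell=b^{-3/4}$ then gives \eqref{v2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Along a trajectory, $|db/dt|\le|u|\le C_0b^{1/4}$, so that $b(t)^{3/4}\le b(0)^{3/4}+C_0t$. Together with \eqref{struct}, this proves the first estimate. Next let $K=1+\|\omega(t)\|_{L^\infty}$. We use \eqref{v2} where $b\le K$, and \eqref{v1} with $\ell=K^{-3/4}$ where $b\ge K$. In both cases $|u|\le C_0K^{1/4}$, which is the second estimate.
\end{proof}

From now on $u^0\neq0$ is alternating. We set
$$
E=\int_\Sigma|u|^2\,dx,\qquad \cE_\rho(t)=\int_{\Sigma\cap\{r\le\rho\}}\min(1,r)\,|u(t)|^2\,dx .
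$$
By symmetry, the integral over $\cD$ of a function of $r$, $|u|$ and $|\omega|$ equals $4\pi m$ times its integral over $\Sigma$. In particular $E$ is a positive constant.

The next proposition says that the energy cannot be far from the axis unless a definite amount of vorticity is there too.

\begin{proposition}\label{dich}
There exist $\rho_0\ge3$ and $c_*>0$, depending on $u^0$, such that for all $t\ge0$ and $\rho\ge\rho_0$,
$$
\cE_{2\rho}(t)\ge c_*\qquad\text{or}\qquad\int_{\Sigma\cap\{r\ge\rho\}}r\,|w(t)|\,dx\ge c_*\Big(\frac\rho{\log\rho}\Big)^{1/2}.
$$
\end{proposition}

\begin{proof}
We first claim that
\begin{equation}\label{psib}
|\psi(t,r,\theta)|\le C_0\,(r\log r)^{1/2}\qquad\text{for }r\ge3 .
\end{equation}
Fix $r_1\ge3$ and $|\theta_1|\le\beta$. Regard $(r,\theta)$ as Euclidean coordinates, and let $B$ be the unit disc centered at $(r_1,\theta_1)$. Since $\beta<1$, the function $\psi$ vanishes at some point of $B$. Its gradient in these coordinates is $(-bu_s,ru_r)$. By \eqref{v2}, this gradient is bounded on $B$ by $C_0r_1^{5/4}$, and
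$$
\int_B(b^2u_s^2+r^2u_r^2)\,dr\,d\theta\le Cr_1\int_{\RR^2}|u|^2\,dx\le C_0r_1 .
$$
Lemma \ref{BGl} with $\delta=1/r_1$ proves \eqref{psib}.

We now multiply \eqref{ell} by $\chi(r/\rho)\psi$ and integrate over $\Sigma$ with respect to $dr\,d\theta$. There is no boundary term on the sides. By \eqref{poinc}, the boundary term at $r=N$ is at most $N\int|u(N,\theta)|^2d\theta$, which tends to zero along a sequence. Thus
$$
\int_\Sigma\chi(r/\rho)\,|u|^2\,dx=\int_\Sigma\chi(r/\rho)\,\psi w\,dx+\frac1\rho\int_\Sigma\chi'(r/\rho)\,\frac\psi b\,u_s\,dx .
$$
By \eqref{poinc} again, the last term is at most $CE/\rho$. Since $(\log r)/r$ decreases for $r\ge3$, we deduce from \eqref{psib} that
$$
\int_{\Sigma\cap\{r\ge2\rho\}}|u|^2\,dx\le C_0\Big(\frac{\log\rho}\rho\Big)^{1/2}\int_{\Sigma\cap\{r\ge\rho\}}r|w|\,dx+\frac{CE}\rho .
$$
Suppose that the second alternative fails. If $c_*$ is small and $\rho_0$ is large, the right-hand side is at most $E/2$. By \eqref{v2}, there is $\delta\in]0,1]$, independent of $t$, such that the energy in $\Sigma\cap\{r\le\delta\}$ is at most $E/4$. Hence $\cE_{2\rho}(t)\ge\delta E/4$, and it suffices to take $c_*\le\delta E/4$.
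\end{proof}

We can now prove the decay of the local energy. We write $w_-=\max(-w,0)$.

\begin{proposition}\label{mor}
We have
\begin{equation}\label{m1}
\int_0^\infty\!\!\int_\Sigma\frac r{b^4}\,|u|^2\,dx\,dt\le640\,\beta\,\|w^0\|_{L^1(\Sigma)} .
\end{equation}
Moreover, for all $\rho\ge2$ and $T\ge0$,
\begin{equation}\label{m2}
\int_0^T\cE_\rho(t)\,dt\le C_0\,\rho\,\Big(1+\int_\Sigma\min(r,\rho)\,w_-(T)\,dx\Big).
\end{equation}
\end{proposition}

\begin{proof}
At all times $|\int_\Sigma\varphi_0w\,dx|\le\beta\|w^0\|_{L^1(\Sigma)}$. Hence \eqref{m1} follows from Propositions \ref{mult} and \ref{key}.

To prove \eqref{m2}, we apply Lemma \ref{farmult} with
$$
\varphi=(\theta+\beta)f(r),\qquad f(r)=\chi(r)\,\frac{\rho\,r}{\rho+r}\le\min(r,\rho).
$$
The constant $A$ can be chosen independent of $\rho$. For $r\ge2$,
$$
\Big(\frac fr\Big)'=-\frac\rho{(\rho+r)^2},\qquad f'=\frac{\rho^2}{(\rho+r)^2},\qquad r|f''|\le2f' .
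$$
For $2\le r\le\rho$ this gives $(f/r)'\le-1/(4\rho)$ and $f'/(2r)\ge1/(8\rho)$. We use \eqref{f2} for $r\ge2$ and \eqref{f1} for $r\le2$. Since $r^{-3}\le4r/b^4$ for $r\ge1$, we get
$$
\cQ_\varphi(u)\le-\frac1{8\rho}\,|u|^2\,{\bf 1}_{\{2\le r\le\rho\}}+C\,\frac r{b^4}\,|u|^2 .
$$
Proposition \ref{mult} and \eqref{m1} now imply
$$
\frac1{8\rho}\int_0^T\!\!\int_{\Sigma\cap\{2\le r\le\rho\}}|u|^2\,dx\,dt\le C_0+\int_\Sigma\varphi\,w^0\,dx-\int_\Sigma\varphi\,w(T)\,dx .
$$
As $0\le\varphi\le2\beta\min(r,\rho)$, the right-hand side is at most
$$
C_0+2\beta\int_\Sigma r|w^0|\,dx+2\beta\int_\Sigma\min(r,\rho)\,w_-(T)\,dx .
$$
The contribution of the region $r\le2$ to $\cE_\rho$ is controlled directly by \eqref{m1}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\subsubsection*{Step 1: Escape of the energy}
The integral on the right of \eqref{m2} is at most $\rho\|w^0\|_{L^1(\Sigma)}$. This proves \eqref{LED}.

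Let $\zeta\in C_c^\infty(\RR^2)$. By \eqref{stream} and \eqref{ell},
$$
g(t):=\int_{\RR^2}\zeta\,w(t)\,dx=\int_{\RR^2}\Big(\frac{\partial_\theta\zeta}r\,u_r-\frac{\partial_r\zeta}b\,u_s\Big)dx .
$$
Since $1/r$ is locally integrable, the Cauchy--Schwarz inequality and \eqref{m1} show that $g\in L^2(\RR_+)$. On the other hand, $g'=\int w\,v\cdot\nabla\zeta\,dx$ is bounded, by \eqref{v2}. Therefore $g(t)\to0$. Thus $w(t)$, and hence $\omega(t)$, tends to zero in the sense of distributions.

By Lemma \ref{divcurl} and \eqref{struct}, the family $(u(t))_{t\ge0}$ is bounded in $C^{1/2}$ on each compact subset of $\cD$. Every locally uniform limit of $u(t)$ along a sequence $t\to+\infty$ belongs to $L^2(\cD)$, and has zero divergence and zero curl. It is therefore zero, which proves i).

\subsubsection*{Step 2: Proof of \eqref{meas}}
It suffices to consider large $K$. Let
$$
\Lambda(t)=\int_\Sigma b\,|w(t)|\,dx=\frac{\|\omega(t)\|_{L^1}}{4\pi m},\qquad J_K=\{t\ge0:\ \Lambda(t)\le K\}.
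$$
Take $\rho=4c_*^{-2}K^2\log K$. For large $K$ we have $\rho\ge\rho_0$ and $c_*(\rho/\log\rho)^{1/2}>K$. Proposition \ref{dich} then shows that $\cE_{2\rho}\ge c_*$ on $J_K$. For every $T\in J_K$, we deduce from \eqref{m2} that
$$
c_*\meas\big(J_K\cap[0,T]\big)\le\int_0^T\cE_{2\rho}(t)\,dt\le C_0\,\rho\,\big(1+\Lambda(T)\big)\le C_0K^3\log K .
$$
Letting $T$ tend to $\sup J_K$ within $J_K$, we get $\meas J_K\le C_0K^3\log K$. The volume of the set $\{\omega(t)\ne0\}$ is finite and constant, so $\Lambda(t)\le C_0\|\omega(t)\|_{L^p}$ for every $p\in[1,\infty]$. The first inequality in \eqref{meas} follows.

If $R(t)\le K$ and $K\ge\rho_0$, then Proposition \ref{dich} with $\rho=K$ gives $\cE_{2K}(t)\ge c_*$. The second inequality in \eqref{meas} is thus a consequence of \eqref{LED}.

\subsubsection*{Step 3: Passage to the limit}
Since $|w|$ is transported,
$$
|\Lambda'(t)|\le\int_\Sigma|u_r|\,|w|\,dx\le E^{1/2}\,\|w^0\|_{L^2(\Sigma)} .
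$$
Hence $\Lambda$ is Lipschitz on $\RR_+$, and each point of $J_K$ is the left endpoint of an interval of fixed length contained in $J_{K+1}$. As $J_{K+1}$ has finite measure, $J_K$ is bounded. This means that $\Lambda(t)\to+\infty$, and so $\|\omega(t)\|_{L^p}\to+\infty$ for every $p$. \qed

\subsection{Proof of Theorem \ref{signed}}

After a rotation of angle $2\beta$ if necessary, we may assume that $w^0\ge0$ in $\Sigma$. Then $w(t)\ge0$ in $\Sigma$ for all $t$, and \eqref{m2} becomes
\begin{equation}\label{m3}
\int_0^\infty\cE_\rho(t)\,dt\le C_0\,\rho\qquad\text{for all }\rho\ge2 .
\end{equation}
This is the first assertion.

\subsubsection*{Step 1: The vorticity does not come back}
We claim that for $\rho\ge2$ and $0\le s\le t$,
\begin{equation}\label{noret}
\int_{\Sigma\cap\{r\ge\rho\}}r\,w(t)\,dx\ge\int_{\Sigma\cap\{r\ge2\rho\}}r\,w(s)\,dx-C_0 .
\end{equation}
We apply Lemma \ref{farmult} with $f(r)=r\chi(r/\rho)$, for which $A$ is independent of $\rho$, and with $\varphi_\pm=(\theta\pm\beta)f$. These multipliers vanish for $r\le\rho$. Using \eqref{f1} for $\rho\le r\le2\rho$, and \eqref{f2} for $r\ge2\rho$, where $f=r$, we find
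$$
\cQ_{\varphi_\pm}(u)\le\frac C\rho\,|u|^2\,{\bf 1}_{\{\rho\le r\le2\rho\}}+C\,\frac r{b^4}\,|u|^2 .
$$
By \eqref{m3} and \eqref{m1}, the integral of the right-hand side over $\RR_+\times\Sigma$ is bounded independently of $\rho$. We use Proposition \ref{mult} for $\varphi_+$ on $[0,s]$ and for $\varphi_-$ on $[s,t]$. This gives
\begin{gather*}
\int_\Sigma(\beta+\theta)f\,w(s)\,dx\le2\beta\int_\Sigma r\,w^0\,dx+C_0,\\
\int_\Sigma(\beta-\theta)f\,w(s)\,dx\le\int_\Sigma(\beta-\theta)f\,w(t)\,dx+C_0 .
\end{gather*}
Adding these inequalities and using $w(t)\ge0$, we obtain
$$
2\beta\int_\Sigma f\,w(s)\,dx\le2\beta\int_\Sigma f\,w(t)\,dx+C_0,
$$
which implies \eqref{noret}.

\subsubsection*{Step 2: Proof of \eqref{far}}
Let $\rho=c_0t$, with $c_0$ small and $t$ large. By \eqref{m3},
$$
\frac1t\int_0^t\cE_{4\rho}(s)\,ds\le4C_0c_0<c_* ,
$$
so $\cE_{4\rho}(s)<c_*$ for some $s\in[0,t]$. Proposition \ref{dich}, applied with $2\rho$, gives
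$$
\int_{\Sigma\cap\{r\ge2\rho\}}r\,w(s)\,dx\ge c_*\Big(\frac{2\rho}{\log(2\rho)}\Big)^{1/2}.
$$
Since $|\omega|\ge r|w|$, estimate \eqref{far} follows from \eqref{noret}.

\subsubsection*{Step 3: Consequences}
Assertion i) follows from \eqref{far} and from $\|\omega\|_{L^1}\le C_0\|\omega\|_{L^p}$. In case ii), $|\omega|=b$ wherever $\omega\ne0$, so that $\|\omega(t)\|_{L^\infty}\ge R(t)$. In case iii), let $K=\|\omega(t)\|_{L^\infty}$. In the region $r\ge c_0t$ we have $|w(t)|\le K/(c_0t)$. As $w(t)$ is a rearrangement of $w^0$, estimate \eqref{far} yields
$$
c_0\Big(\frac t{\log t}\Big)^{1/2}\le2\pi K\,\meas\Big\{0<|w^0|\le\frac K{c_0t}\Big\}\le C_0\,K^{1+1/\alpha}\,t^{-1/\alpha}.
$$
Solving for $K$ gives iii). \qed

\section*{Appendix}
\setcounter{lemma}{0}
\renewcommand{\thelemma}{A.\arabic{lemma}}

We check here the inequality used in the proof of Proposition \ref{key}. This is where the restriction $\beta\le\pi/4$, that is, the presence of two lines of symmetry, is essential to the argument.

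\begin{lemma}\label{alg}
Let $0<\tau\le1$ and $|\theta|\le\pi/4$. Let $W$, $D$ and $Y$ be as in the proof of Proposition \ref{key}. Then
$$
W^2-D^2-Y^2\ge\frac\tau{40}.
$$
\end{lemma}

\begin{proof}
By parity we may assume that $\theta\ge0$. Then
$$
\theta\le0.786,\qquad0\le\gamma\le0.3,\qquad0\le d\le\frac{\theta^3}6\le0.103\,\theta,\qquad\frac1{\sqrt2}\le W\le1 .
$$

\noindent{\it Step 1: Estimate of $Y$.}
Let $Z_1$ and $Z_2$ be the two terms of $Z$ in \eqref{YZ}. Clearly $0\le Z_1\le21$. The polynomial $4-3\tau-5\tau^2$ is positive for $\tau\le0.64$ and negative for $\tau\ge2/3$, and
$$
4-3\tau-5\tau^2+4\tau^3=(1-\tau)(4+\tau-4\tau^2)\ge0 .
$$
Hence $-24\tau^5\,{\bf 1}_{\{\tau>0.64\}}\le Z_2\le24\,(2/3)^2<11$, and so
$$
-2.48\,\theta\,\tau^5\,{\bf 1}_{\{\tau>0.64\}}\le d\,Z\le3.3\,\theta\le2\,\frac{3+\tau}{1+\tau}\,\theta .
$$
It follows that
$$
\frac{1+\tau}{\sqrt\tau}\,|Y|\le0.786\,\Big(\sqrt\tau\,(1-\tau)(3+\tau)+2.48\,\tau^5(1-\tau^2)\,{\bf 1}_{\{\tau>0.64\}}\Big).
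$$
The function $\sqrt\tau\,(1-\tau)(3+\tau)$ increases up to $\tau=(\sqrt{24}-3)/5=0.379\ldots$, where it is less than $1.3$, and then decreases. It is less than $1.05$ at $\tau=0.64$. Moreover,
$$
\tau^5(1-\tau^2)\le\frac27\Big(\frac57\Big)^{5/2}<0.124 .
$$
The expression in parentheses is therefore at most $1.36$, and
\begin{equation*}
Y^2\le\frac{1.15\,\tau}{(1+\tau)^2}\le0.2875 .
\end{equation*}

\noindent{\it Step 2: The case $D\ge0$.}
Here $D\le W(1-\tau)/(1+\tau)$. Thus
$$
W^2-D^2-Y^2\ge\frac{(4W^2-1.15)\,\tau}{(1+\tau)^2}\ge\frac{0.85\,\tau}{4}.
$$

\noindent{\it Step 3: The case $D<0$.}
Since $W/(1+\tau)\ge0.35$, we have
$$
|D|\le(1-\tau)(3.6\,\tau^2-0.35).
$$
On $[0,1]$ this cubic attains its maximum at $\tau=0.712\ldots$, and the maximum is less than $0.43$. Therefore
$$
W^2-D^2-Y^2\ge0.5-0.185-0.2875>\frac1{40}.
$$
The lemma is proved.
\end{proof}

\end{document}
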